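\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\W}{\mathbf W}
\newcommand{\B}{\mathbf B}
\newcommand{\M}{\mathbf M}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\noi}{\noindent}

\begin{document}

\title{\bf LIMITING LAWS FOR PLANAR BROWNIAN MOTION PENALIZED BY ITS SELF-INTERSECTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noi{\bf Abstract.} Let $\gamma_t$ be the renormalized self-intersection local time of planar Brownian motion. The Edwards polymer of length $t$ is Wiener measure penalized by $e^{-\beta\gamma_t}$. For every $\beta>0$ we prove that it converges as $t\to\infty$ in two situations: in the whole plane, with any non-zero drift; and without drift, when the path is conditioned to stay in a half-plane from a fixed time on. Convergence holds in total variation on bounded time intervals. Both results follow from the construction of a $\sigma$-finite measure which also governs further penalizations by the minimum, the local time and the down-crossings of one coordinate. We decompose the limiting paths into independent blocks. With drift, we obtain the density martingale, an equivalent of the partition function and a law of large numbers. The case with neither drift nor constraint remains open.

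\medskip
\noi{\bf Key words and phrases}: penalization, Edwards model, self-intersection local time, last passage time, renewal.

\noi{\bf AMS subject classifications}: 60J65, 60J55, 60K05, 82D60.

\section{Introduction}

\noi{\bf 1.1} Let $P$ be Wiener measure and $(F_t)$ a non-negative adapted process. The penalization problem asks whether $E[1_\Gamma F_t]/E[F_t]$ converges as $t\to\infty$ for all $\Gamma\in\F_s$, and what the limiting process is. Roynette, Vallois and Yor \cite{RVY} solve it on the line for weights built from the extrema, the local time at $0$ and the number of down-crossings. Their weights are functions of a finite-dimensional Markov process, whose semigroup can be estimated explicitly.

\medskip
\noi{\bf 1.2} The basic Brownian penalization of statistical mechanics, Edwards' model of a polymer \cite{Ed}, is not of this kind. Let $X=(Y,Y')$ be planar Brownian motion, $p_\delta$ its transition density, and
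\[
\gamma_t=\lim_{\delta\to0}\iint_{0\le u<v\le t}\big(p_\delta(X_v-X_u)-E[p_\delta(X_v-X_u)]\big)\,du\,dv .
\]
Varadhan \cite{Va} proved that $F_t=e^{-\beta\gamma_t}$ is integrable, so the model exists for finite $t$. Najnudel \cite{Na} asked whether it can be defined for paths of infinite length. He gave a positive answer in dimension one, using the Ray--Knight theorems. These have no planar counterpart, and we know of no earlier convergence result in dimension two.

\medskip
\noi{\bf 1.3} Fix $\beta>0$ and $\lambda\ge0$. We normalize the weight as
\begin{equation}\label{w}
w_t=\exp\Big(\lambda Y_t-\beta\gamma_t-\frac{\beta}{2\pi}\,t\log t-\kappa t\Big),\qquad Z_t=E[w_t],
\end{equation}
where $\kappa=\kappa(\beta,\lambda)$ is the real number for which $Z_t=e^{o(t)}$. Let
\[
G_t=\sup\{u\le t:Y_u\le0\},\qquad I_t=-\inf_{u\le t}Y_u ,
\]
and write $G,I$ when $t=\infty$. If $\omega$ is a finite path, $J(\omega,\omega')$ denotes the intersection local time of $\omega$ with the path $\omega'$ attached to its endpoint.

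\begin{theo}\label{main}
For all $\beta>0$ and $\lambda\ge0$ there are a positive function $(h_t)$ and a measure $\W$ on $\mathcal C(\mathbb R_+,\mathbb R^2)$ with the following properties.
\begin{enumerate}
\item $Y_t\to+\infty$ $\W$-a.e., and $0<\W(G\le s)<\infty$ for every $s>0$.
\item For every $s>0$,
\[
\lim_{t\to\infty}\ \sup_{\Gamma\in\F_s}\Big|\frac{E[w_t;\Gamma,\,G_t\le s]}{h_t}-\W(\Gamma,\,G\le s)\Big|=0 .
\]
\item For a path $\omega$ of duration $s$, put $\Psi(\omega)=\W[e^{-\beta J(\omega,X)};\,I<Y_s(\omega)]$. Then
\begin{equation}\label{AY}
\W(\Gamma,\,G\le s)=E\big[1_\Gamma\, w_s\,\Psi(X_u,\,u\le s)\big],\qquad\Gamma\in\F_s .
\end{equation}
\end{enumerate}
\end{theo}

\noi For $\beta=\lambda=0$, the analogue of (\ref{AY}) is $\W(\Gamma,G\le s)=E[1_\Gamma Y_s^+]$. This describes the positive half of the measure by which Najnudel, Roynette and Yor \cite{NRY} unify Brownian penalizations.

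For $s\le s'\le t$ we have $\{G_t\le s\}=\{G_{s'}\le s\}\cap\{G_t\le s'\}$. Hence the case $\lambda=0$ of Theorem \ref{main} gives the infinite polymer in a half-plane.

\begin{theo}\label{half}
Let $\beta,s>0$. The Edwards measure $e^{-\beta\gamma_t}P/E[e^{-\beta\gamma_t}]$, conditioned on $\{Y_u>0,\ s<u\le t\}$, converges to $\W(\,\cdot\mid G\le s)$ in total variation on every $\F_{s'}$.
\end{theo}

\noi The probability $Q_t=w_tP/Z_t$ is the Edwards measure of Brownian motion with drift $(\lambda,0)$. If $\lambda>0$, no constraint is needed.

\begin{theo}\label{drift}
Let $\beta,\lambda>0$. Then $\W$ is finite. Let $Q$ be its normalization.
\begin{enumerate}
\item $Q_t\to Q$ in total variation on every $\F_s$. The density of $Q$ on $\F_s$ is the positive $P$-martingale
\[
M_s=w_s\,Q\big[e^{-\beta J(\omega,X)}\big]_{\omega=(X_u,\,u\le s)} .
\]
\item $E[e^{\lambda Y_t-\beta\gamma_t}]\sim C\,t^{\beta t/2\pi}e^{\kappa t}$ for some $C\in(0,\infty)$.
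\item There is a constant $v>0$ such that $X_t/t\to(v,0)$, $Q$-a.s.
\end{enumerate}
\end{theo}

\noi{\bf 1.4} Let $f_t$ be a fixed bounded non-negative functional evaluated on $(X_u,u\le G_t)$. Examples, as in \cite{RVY}, are functions of $I_t$, of the local time of $Y$ at $0$, and of its down-crossings of a negative interval. On $\{G_t\le s\}$ we have $f_t=f_s$. The theorems, with the tightness of $G_t$ for $\lambda>0$ (Lemma \ref{tail}), therefore give the following limits whenever they are non-zero.

\begin{center}
\begin{tabular}{|c|c|c|}\hline
Drift & $F_t$ & Limit, up to normalization\\ \hline
$\lambda=0$ & $f_t\,1_{\{G_t\le s\}}\,e^{-\beta\gamma_t}$ & $f_\infty1_{\{G\le s\}}\W$\\ \hline
$\lambda>0$ & $f_t\,e^{\lambda Y_t-\beta\gamma_t}$ & $f_\infty\W$\\ \hline
\end{tabular}
\end{center}

\noi{\bf 1.5} The closest results concern lattice walks. Lawler, Schramm and Werner \cite[Appendix]{LSW} construct the infinite half-space self-avoiding walk. They use Kesten's ratio limit theorem and Kesten's relation for irreducible bridges \cite{Ke}; the latter rests on the unfolding of Hammersley and Welsh \cite{HW}. We follow this outline. Ioffe and Velenik \cite{IV} treat repulsive lattice walks with drift, for which they also prove a local limit theorem.

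Three steps of the outline need other arguments in the continuum.

First, Brownian motion has no point of increase, and the path before a given time always interacts with the path after it. We obtain an exact renewal structure by integrating out the crossing of a strip, in the spirit of Nummelin's splitting \cite{Nu}.

Second, a lattice bridge can be prolonged at a bounded cost. Here the cost depends on the occupation measure near the endpoint, which is unbounded. This is the main difficulty, since the unfolding yields only a logarithmic gain: $\log K$, where $K$ is a generating function. We show that the loss is at most of order $(\log\log K)^2$.

Third, we replace Kesten's pattern argument for the ratio limit by Brownian scaling.

\medskip
\noi{\bf 1.6} Section \ref{sw} studies the weight. Section \ref{sr} builds the renewal structure, and Section \ref{sk} proves that it is not defective. Theorem \ref{main} is proved in Section \ref{sp} and Theorem \ref{drift} in Section \ref{sq}. Section \ref{sf} lists what remains open.

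\section{Notation}

\begin{itemize}
\item Paths start at $0$ unless otherwise stated, and $\zeta$ is the duration of a finite path. We set $\omega[s,t]=(\omega(s+u)-\omega(s))_{u\le t-s}$ and write $\oplus$ for concatenation. The reversal of $\omega$ is $\check\omega(u)=\omega(\zeta)-\omega(\zeta-u)$, and $\bar\omega$ is its image under $Y\mapsto-Y$. The same symbols are used for measures on paths.
\item A \emph{level} is a value of $Y$, and $T_x$ is the hitting time of level $x$. For $x\ge0$, $G^x=\sup\{u:Y_u\le x\}$, so that $G=G^0$. The functionals $G^x$ and $I$ are also applied to finite paths.
\item $R$ is the planar process started at $0$ whose coordinates are a three-dimensional Bessel process and an independent Brownian motion.
\item The positive constants $c,C$ may depend on $\beta,\lambda$ and on other fixed parameters.
\end{itemize}

\noi We use the following classical facts.

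\medskip
\noi{\bf (a) Intersection local times} \cite{LG,Ro,Va,BC}. The centered self-intersection local time is jointly continuous in its space and time variables. Thus, almost surely,
\[
\alpha(X[s,t])=\lim_{\delta\to0}\Big(\iint_{s\le u<v\le t}p_\delta(X_v-X_u)\,du\,dv-\frac{t-s}{2\pi}\big(\log\tfrac1\delta-1\big)\Big)
\]
exists for all $s\le t$ and is continuous. One has $\alpha_t:=\alpha(X[0,t])=\gamma_t+(t\log t)/2\pi$, and $E[e^{-q\gamma_1}]<\infty$ for all $q>0$. The intersection local time $J\ge0$ of two pieces of the path is the limit of the corresponding double integral of $p_\delta$. It vanishes if their ranges are disjoint, and
\[
\alpha(\omega\oplus\omega')=\alpha(\omega)+\alpha(\omega')+J(\omega,\omega').
\]
The functional $\alpha$ is invariant under reversal and isometries. Multiplying time by $\theta$ and space by $\sqrt\theta$ changes it into
\begin{equation}\label{scal}
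\theta\alpha+\theta\zeta(\log\theta)/2\pi .
\end{equation}

\noi{\bf (b) Path decompositions} \cite{Wi}, \cite[Chapters VII and XII]{RY}. Let $\mathbf n$ be It\^o's measure of positive excursions, normalized by $\mathbf n(T_x<\infty)=1/x$, with an independent Brownian second coordinate. Put
\[
\mathbf P=\int_0^\infty\! P(X[0,t]\in\cdot)\,dt,\quad
\M=\int_0^\infty\!\mathbf n(X[0,t]\in\cdot,\,t<\zeta)\,dt,\quad
\B_x=\mathbf n(X[0,T_x]\in\cdot,\,T_x<\infty).
\]
The paths of $\B_x$ are called \emph{bridges} of height $x$. The probability $x\B_x$ is the law of $R[0,T_x]$ and is invariant under reversal. The Markov property and the decomposition at the maximum of $Y$ give
\begin{gather}
\B_{x+d}=\B_x\oplus P(X[0,T_d]\in\cdot,\ I_{T_d}<x),\label{BB}\\
\mathbf P=\tfrac12\,\check\M\oplus\bar\M,\qquad
\M=\int_0^\infty\B_x\oplus\bar\M(\cdot\,;I<x)\,dx .\label{PM}
\end{gather}
Under $P$, the reversal of $X[0,T_x]$ is $R$ stopped at its last passage at level $x$. If $x\ge1$ and $\rho_x$ is the last visit to level $x-1$ before $T_x$, then $X[0,\rho_x]$, $X[\rho_x,T_x]$ and $X[T_x,\infty)$ are independent. The middle path has law $\nu:=\B_1$.

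\medskip
\noi{\bf (c) First moments.} Suppose the mean occupation density of a random path $\eta$ is bounded by an upper semicontinuous function $g\le C(1+\log^+|\cdot|^{-1})$. Let $\omega$ be a path whose first coordinate has bounded local times, as is a.e.\ the case below. By Fatou's lemma,
\begin{equation}\label{first}
E[J(\omega,\eta)]\le\int_0^\zeta g(\omega(u)-\omega(\zeta))\,du .
\end{equation}
For $R$ started at $z=(r,0)$, the mean occupation density at $y$, $y_1>0$, is
\begin{equation}\label{green}
\frac{y_1}{2\pi r}\log\Big(1+\frac{4ry_1}{|y-z|^2}\Big).
\end{equation}
For $R$ started at $0$ it is at most $\frac2\pi1_{\{y_1\ge0\}}$.

\section{The weight and Brownian scaling}\label{sw}

\begin{lemma}\label{lw}
\begin{enumerate}
\item The variable $\sup_{0\le s\le t\le1}e^{-\alpha(X[s,t])}$ has moments of all orders.
\item The limit $\kappa(\beta,\lambda)=\lim_t t^{-1}\log E[e^{\lambda Y_t-\beta\alpha_t}]$ exists and equals the infimum over $t$. It is finite and convex on $(0,\infty)\times\mathbb R$, and
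\begin{equation}\label{kscal}
\kappa(\beta\theta,\lambda\sqrt\theta)=\theta\kappa(\beta,\lambda)+\beta\theta(\log\theta)/2\pi .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
1) Let $\xi_k$ be $2^k$ times the largest negative part of $\alpha$ over the dyadic subintervals of $[0,1]$ of length $2^{-k}$. By (\ref{scal}), $E[e^{q\xi_k}]\le C_q^{k+1}$. Every interval is a union of dyadic intervals, at most two of each length. Hence $-\alpha(X[s,t])\le2\sum_k2^{-k}\xi_k$. Apply H\"older's inequality with exponents $2^{k+1}$, $k\ge0$.

2) The expectation is locally bounded in $t$, and submultiplicative because $J\ge0$ (compare \cite{BC}). This gives the limit. Under the drift $(1,0)$, the mean intersection local time of $X[0,1]$ with its whole future is at most $\int_0^\infty(u\wedge1)(2\pi u)^{-1}e^{-u/2}du$. So the mean of $\alpha_n$ is at most $Cn$, and Girsanov's formula with Jensen's inequality gives $\kappa>-\infty$. Convexity follows from H\"older's inequality, and (\ref{kscal}) from (\ref{scal}).
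\end{proof}

For a finite path set $w=\exp(\lambda Y_\zeta-\beta\alpha-\kappa\zeta)$, in agreement with (\ref{w}). Then
\begin{equation}\label{mult}
w(\omega\oplus\omega')=w(\omega)w(\omega')e^{-\beta J(\omega,\omega')},\qquad w(\check\omega)=w(\omega),\qquad 1\le Z_t=e^{o(t)} .
\end{equation}
Let $w^*\ge1$ be the supremum of $w$ over sub-paths. It is submultiplicative, and $w_1^*$ has all moments.

For small $r$, the expectation of $w_1^*$ on the event that the oscillation of $Y$ on $[0,1]$ is at most $r$ is less than $1$. Let $\tau_*$ be the time at which the oscillation reaches $r$. Cutting at integer times gives
\begin{equation}\label{norm}
E[(1+\tau_*)\,w^*_{\tau_*}]<\infty .
\end{equation}
By (\ref{scal}) and (\ref{kscal}), scaling turns the weight $w$ for $(\beta,\lambda)$ into the weight $w$ for $(\beta\theta,\lambda\sqrt\theta)$. So \emph{we may assume that (\ref{norm}) holds with $r=6$, both for $(\beta,\lambda)$ and for $(\beta,0)$}. It follows that
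\begin{equation}\label{base}
\M[w;\ \sup Y<3]<\infty,\qquad\B_x[w]<\infty\quad(0<x\le1).
\end{equation}
For the first bound, reflect the first identity of (\ref{PM}) and restrict its first factor to paths of oscillation less than $1$. For the second, consider the part of $X[0,T_x]$ after its last visit to level $0$, on the independent event $\{I_{T_x}<1\}$.

The next lemma says that a bounded change of duration can be achieved by a dilation. Put $X^\theta_u=\theta^{-1/2}X_{\theta u}$.

\begin{lemma}\label{dil}
Let $L,\varepsilon>0$. There is $c>0$ such that, for large $t$, all $v\in[0,L]$ and all functionals $0\le F\le1$, the numbers
\[
z=E[w_tF(X[0,t])],\qquad z'=E[w_{t+v}F(X^{1+v/t}[0,t])]
\]
satisfy $z\le e^\varepsilon z'+e^{-ct}$ and $z'\le e^\varepsilon z+e^{-ct}$.
\end{lemma}

\begin{proof}
Let $\Xi=-\beta\alpha+\lambda Y_\zeta/2-(\kappa+\beta/2\pi)\zeta$. Since $\kappa$ is locally Lipschitz, (\ref{kscal}) gives, for small $q$ of either sign,
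\[
\lim_t t^{-1}\log E[w_te^{q\Xi_t}]=\kappa(\beta+q\beta,\lambda+q\lambda/2)-\kappa-q(\kappa+\beta/2\pi)=O(q^2).
\]
Fix a small $\delta<\varepsilon/L$, and call a path typical if $|\Xi|\le\delta\zeta$ and $|Y_\zeta|\le\zeta/\delta$. By the exponential Chebyshev inequality, $E[w_t;X[0,t]\mbox{ is not typical}]\le e^{-ct}$ for large $t$.

By (\ref{scal}), a dilation with time factor $\theta$ near $1$ changes $\log w$ by
\[
(\theta-1)\,\Xi+O\big((\theta-1)^2(\zeta+|Y_\zeta|)\big).
\]
So if one of the paths $X[0,t+v]$ and $X^{1+v/t}[0,t]$ is typical, their weights differ by a factor at most $e^\varepsilon$ for large $t$. Since $X^{1+v/t}$ is a Brownian motion, both inequalities follow.
\end{proof}

\section{A renewal structure}\label{sr}

A finite path which reaches level $x\ge1$ splits into its \emph{past} $\omega^-=\omega[0,\rho_x]$, its \emph{gate} $\omega[\rho_x,T_x]$ and its \emph{future} $\omega^+=\omega[T_x,\zeta]$. Let $\tau$ be the duration of the gate. Integrating out the gate produces the kernel
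\begin{equation}\label{k}
k(\omega^-,\tau,\omega^+)=\int w(\eta)\,e^{-\beta J(\omega^-,\eta)-\beta J(\eta,\omega^+)}\,\nu(d\eta\mid\zeta=\tau).
\end{equation}
For a constant $c_1$, put
\[
b(\omega)=1_{\{I<1/2\}}\exp\Big(-c_1\int_0^\zeta1_{\{Y_u\le0\}}\,du\Big),\qquad a(\omega)=b(\check\omega).
\]

\begin{lemma}\label{gate}
There are $c_0,c_1>0$ and a Borel set $\T\subset[1,2]$ with $\nu(\zeta\in\T)>0$ such that
\[
c_0\,a(\omega^-)\,b(\omega^+)\le k(\omega^-,\tau,\omega^+)\le C,\qquad\tau\in\T .
\]
\end{lemma}

\begin{proof}
By (\ref{base}), we can choose $\T$ so that $\nu[w\mid\zeta=\tau]\le C$ and $\nu(w\ge c\mid\zeta=\tau)\ge1/2$ on $\T$. This gives the upper bound.

Let $f_y(u)du$ be the probability that linear Brownian motion from $y$ leaves $(0,1)$ through $1$ at a time in $du$. The sine expansion gives $f_y(u)\le Cy$ for $u\ge1/2$. The density of $\zeta$ under $\nu$ is bounded below on $[1,2]$. By the entrance law of $\mathbf n$, the mean occupation density under $\nu(\cdot\mid\zeta=\tau)$ at a point of level $y\in(0,1)$ is at most
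\[
C\int_0^\tau yu^{-2}e^{-y^2/2u}f_y(\tau-u)\,du\le C\int_0^{1/2}y^2u^{-2}e^{-y^2/2u}du+C\int_0^\infty f_y(u)\,du\le C .
\]
By (\ref{first}), the mean of $J(\omega^-,\eta)$ is at most $C$ times the time spent by $\omega^-$ at or above its final level. By reversal, the mean of $J(\eta,\omega^+)$ is at most $C$ times the time spent by $\omega^+$ at or below level $0$. Jensen's inequality on $\{w(\eta)\ge c\}$ gives the lower bound.
\end{proof}

Given a finite path, we \emph{mark} each level $n\in\{2,4,\dots\}$ that it reaches, independently, with probability
\[
q_n=c_0\,1_\T(\tau)\,a(\omega^-)\,b(\omega^+)/k(\omega^-,\tau,\omega^+),
\]
the decomposition being taken at level $n$. Expectations now include the marks. Let $\sigma_j$ be the hitting time of the $j$-th marked level, or $\infty$ if there is none. Define
\[
H_t=(wb)(X[0,t])\cdot P,\qquad h_t=E[(wb)(X[0,t])].
\]
By Lemma \ref{lw}, $h$ is bounded on compact sets. By continuity of $w$, it is bounded away from $0$ on them.

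The marks have three properties.
\begin{itemize}
\item[(i)] If $q_n>0$, the past lies below level $n-\frac12$ and the future above it, so they do not intersect.
\item[(ii)] For $m>n$ we have $q_m(\omega)=q_{m-n}(\omega[T_n,\zeta])$, since the path before $T_n$ lies strictly below level $m-1$.
\item[(iii)] If $q_n>0$ and $m<n$, then $q_m(\omega)=q_m(\omega[0,\rho_n])$, since the path after $\rho_n$ lies strictly above level $m$. Likewise $b(\omega)=b(\omega[0,\rho_n])$.
\end{itemize}
Restrict $w_t\cdot P$ to the event that $n$ is marked, and integrate over the gate given $\tau$. By (b), (\ref{mult}) and (i), the kernel $k$ cancels. The triple $(\omega^-,\tau,\omega^+)$ is therefore distributed as
\begin{equation}\label{split}
c_0\,(wa)(\omega^-)\,P(X[0,\rho_n]\in d\omega^-)\ 1_\T(\tau)\,\nu(\zeta\in d\tau)\ H_{t-\zeta(\omega^-)-\tau}(d\omega^+),
\end{equation}
with $H_u=0$ for $u<0$. By (ii) and (iii), the other marks are those of $\omega^-$ and $\omega^+$, drawn independently by the same rule. Given all this, the law of the gate is the integrand of (\ref{k}) divided by $k$. The same computation applies when $t$ is replaced by the hitting time of a higher level.

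A \emph{block} is a pair $(\omega,\tau)$. Its duration is $\zeta(\omega)+\tau$ and its height is the final level of $\omega$ plus $1$. Define measures on blocks by
\begin{gather*}
\Lambda_0(d\omega,d\tau)=c_0\,1_\T(\tau)\,\nu(\zeta\in d\tau)\sum_n(wa)(\omega)\,P\big(X[0,\rho_n]\in d\omega,\ X[0,\rho_n]\mbox{ has no mark}\big),\\
\Lambda(d\omega,d\tau)=b(\omega)\,\Lambda_0(d\omega,d\tau).
\end{gather*}
Let $\mu$ be the image of $\Lambda$ under the duration. It is carried by $[1,\infty)$. Iterating (\ref{split}) gives
\begin{equation}\label{ren}
H_t(\sigma_j\in dv)=\mu^{*j}(dv)\,h_{t-v}\quad(v\le t),\qquad h_t=h^0_t+\int_{[0,t]}h_{t-v}\,\mu(dv),
\end{equation}
where $h^0_t=H_t(\sigma_1=\infty)$. Similarly, put
\begin{equation}\label{un}
u_n=E\big[(wbq_n)(X[0,T_n])\big]=c_0\,\nu(\zeta\in\T)\,E\big[(wab)(X[0,\rho_n])\big].
\end{equation}
Then $u_n$ is the mass under $\sum_{j\ge1}\Lambda^{\otimes j}$ of the sequences of total height $n$, and $T_n$ corresponds to their total duration. In particular
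\begin{equation}\label{sumu}
\sum_nu_n=\sum_{j\ge1}\mu(\mathbb R_+)^j .
\end{equation}

\section{Kesten's relation for the Edwards model}\label{sk}

\begin{theo}\label{kesten}
For all $\beta>0$ and $\lambda\ge0$, $\Lambda$ is a probability measure.
\end{theo}

\noi The proof requires four lemmas. Call a path \emph{$A$-regular} if it spends time at most $A\rho$ in every rectangle $[x,x+\rho]\times[y,y+1]$, $\rho>0$. This property passes to sub-paths, reversals and reflections.

\subsection{Most of the mass lies on regular paths}

The first lemma shows that $N$ visits to a square cost much more than $e^{-CN}$. Mollifying at a scale depending on $N$ is borrowed from Nelson \cite{Ne}. Let $\Pi$ be the probability proportional to
\[
\int_{\mathbb R^2}P\big(z+X[0,1]\in\cdot\,,\ z+X[0,1]\mbox{ meets }[0,1]^2\big)\,dz .
\]

\begin{lemma}\label{energy}
Let $J_{ij}$ be the intersection local times of $N$ independent paths of law $\Pi$. For large $N$,
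\[
E\Big[\exp\Big(-2\beta\sum_{i<j}J_{ij}\Big)\Big]\le\exp(-cN^{33/32}).
\]
\end{lemma}

\begin{proof}
1) Consider two independent Brownian paths of duration $1$ with arbitrary starting points. Let $J^\delta$ be the double integral of $p_\delta$ approximating their intersection local time $J$. For even $m$, the Fourier transform gives
\[
E[(J-J^\delta)^m]\le\int\prod_{l=1}^m(1-e^{-\delta|\xi_l|^2/2})\ \Big|E\prod_{l=1}^m\int_0^1e^{i\xi_l\cdot X_u}du\Big|^2d\xi .
\]
The inner expectation is a sum over the $m!$ orderings of the times. The increasing ordering contributes at most $\prod_lC(1+|v_l|^2)^{-1}$, where $v_l=\xi_l+\dots+\xi_m$. The first product is at most $\prod_l(\delta|\xi_l|^2)^{1/4}\le\delta^{m/4}\prod_l(1+|v_l|)$. By the Cauchy--Schwarz inequality over orderings, the moment is at most $(m!)^2(C\delta^{1/4})^m$. Optimizing in $m$,
\begin{equation}\label{JJ}
P(|J-J^\delta|>\delta^{1/8})\le C\exp(-c\delta^{-1/16}).
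\end{equation}

2) Take $\delta=N^{-1/2}$. Call a path bad if it leaves the disc of radius $N^{1/64}$ about $0$. Call a pair of paths bad if neither path is bad and $|J_{ij}-J_{ij}^\delta|>\delta^{1/8}$. By Gaussian tails and (\ref{JJ}), each of these events has probability at most $\exp(-cN^{1/32})$. A union bound shows that, with probability at least $1-\exp(-cN^{33/32})$, there are fewer than $N/4$ bad paths and fewer than $N/8$ disjoint bad pairs.

In that case there is a set $S$ of at least $N/2$ indices containing no bad path or pair. Let $f_i$ be the occupation measure of the $i$-th path convolved with $p_{\delta/2}$. Then $J^\delta_{ij}=\langle f_i,f_j\rangle$ and $\|f_i\|_2^2\le1/\delta$. For $i\in S$, at least half the mass of $f_i$ lies in the disc of radius $N^{1/64}+3$. Hence
\[
2\sum_{i<j}J_{ij}\ge\Big\|\sum_{i\in S}f_i\Big\|_2^2-\frac N\delta-N^2\delta^{1/8}\ge cN^{2-1/32}-N^{3/2}-N^{2-1/16},
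\]
which proves the lemma.
\end{proof}

For $\varepsilon>0$ let $K=\sum_{j\ge0}e^{-\varepsilon j}Z_j$ and $A=(\log K)^{70}$. By (\ref{mult}), $1/\varepsilon\le K<\infty$. Constants below do not depend on $\varepsilon$.

\begin{lemma}\label{reg}
For small $\varepsilon$, $\ \mathbf P[e^{-\varepsilon\zeta}w;\ A\mbox{-regular}]\ge cK$.
\end{lemma}

\begin{proof}
Since $Z_{j+1}\le CZ_t$ for $t\in[j,j+1]$, we have $\mathbf P[e^{-\varepsilon\zeta}w]\ge c(K-1)$. It suffices to show that the mass of irregular paths tends to $0$.

Prolong a path of duration $t\in[j,j+1)$ to time $j+1$ and cut it into $j+1$ \emph{steps} of duration $1$. Bound the weight of the incomplete step by $w^*$. Let $N=\lceil(\log K)^{33}\rceil$. The path is $CN^2$-regular, and thus $A$-regular, unless one of two events occurs.

1) \emph{In some step, the maximal local time of $Y$ exceeds $N$.} This maximum has exponential moments. By (\ref{mult}) and the Cauchy--Schwarz inequality, the mass is at most $CK^2e^{-cN}$.

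2) \emph{Some unit lattice square is met by more than $3N+4$ steps.} Then it is met by complete steps with indices $i_0<\dots<i_N$, where $i_{l+1}-i_l\ge3$. Cut the path at the endpoints of these steps. Discard all interactions between the resulting pieces, except those among the steps $i_1,\dots,i_N$.

The measure $E[w_1;X_1\in dz]$ has a square integrable density, since $w_1\in L^2$. So for $m\ge2$ the density of $E[w_m;X_m\in dz]$ is at most $CZ_{m-2}$. After summing over its duration, each of the $N$ intermediate pieces thus contributes at most $CK$ times Lebesgue measure for the starting point of the next step. The initial and final pieces contribute at most $CK$ each. Step $i_0$, together with the sum over squares, contributes a constant. Finally $\Pi[w^2]<\infty$. By the Cauchy--Schwarz inequality and Lemma \ref{energy}, the mass is at most
\[
(CK)^{N+2}\exp(-cN^{33/32}).
\]
Both bounds tend to $0$, because $N^{1/32}/\log K\to\infty$.
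\end{proof}

\subsection{Unfolding}

\begin{lemma}\label{hw}
For small $\varepsilon$, $\ \displaystyle\int_3^\infty\B_x[w;\ A\mbox{-regular}]\,dx\ge\tfrac12\log K-C$.
\end{lemma}

\begin{proof}
This is the argument of \cite{HW}. Denote the integral by $B$. Since $\lambda\ge0$, we have $w(\bar\omega)\le w(\omega)$ whenever $\omega$ ends at a non-negative level. Iterate the second identity of (\ref{PM}) until the remaining path has oscillation less than $3$. By continuity of paths, this takes finitely many steps. It produces bridges, alternately reflected, of heights $x_1>\dots>x_j\ge3$. Discarding the interactions between pieces,
\[
\M[w;\ A\mbox{-regular}]\le\M[w;\ \sup Y<3]\sum_{j\ge0}\frac{B^j}{j!}\le Ce^B
\]
by (\ref{base}). The first identity of (\ref{PM}) and Lemma \ref{reg} now give $cK\le Ce^{2B}$.
\end{proof}

\subsection{Prolonging a bridge}

To pass from bridges to the quantities $u_n$, we must prolong both of their ends. A single prolongation may cost a factor of order $A$. Averaging over the height reduces this to $\log A$.

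Let $p_0>0$ be the probability that $X[0,T_1]$ stays above level $-1$ and that its decomposition at level $1$ satisfies
\begin{equation}\label{gc}
\tau\in\T,\qquad a(\omega^-)>0 .
\end{equation}
Call a path \emph{tame} if it is $D$-regular, has duration at most $D$, and all its sub-paths have $w\ge1/D$. We fix $D\ge1$ so that $R[0,T_5]$ is tame with probability at least $1-p_0/4$. Let $\mathcal E$ be the set of bridges, of any height $x\ge2$, which satisfy (\ref{gc}) at level $x$ and spend time at most $D$ above level $x-2$.

For a bridge and $0<\rho\le1$ put
\[
V_\rho=\int_0^\zeta\log\Big(1+\frac{4\rho^2}{|X_u-X_\zeta|^2}\Big)1_{\{Y_u>Y_\zeta-\rho\}}\,du .
\]
If the bridge is $A$-regular, summing over horizontal bands of height $1$ gives
\begin{equation}\label{V}
V_\rho\le2A\sum_{l\ge0}\int_0^\rho\log\Big(1+\frac{4\rho^2}{y^2+l^2}\Big)dy\le C_0A\rho ,
\end{equation}
with an absolute constant $C_0$. Let $r(\omega)$ be the largest $\rho\in\{1,\frac12,\frac14,\dots\}$ with $V_\rho(\omega)\le C_0D$, or $0$ if there is none. An $A$-regular bridge has $r\ge1/(2A)$.

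\begin{lemma}\label{ext}
Let $x'\ge5$ and $A\ge2$. Let $F\ge0$ be a functional which does not change when a bridge is prolonged by a path staying above level $2$. Then
\[
\int_{3\vee(x'-4)}^{x'-2}\B_x[wF;\ r\ge1/(2A)]\,dx\le C\log A\ \B_{x'}[wF;\ \mathcal E].
\]
\end{lemma}

\begin{proof}
1) Let $\omega$ be a bridge of height $x$ in the range of integration, $r=r(\omega)$ and $d=x'-x\in[2,4]$. Let $\eta$ be a Brownian path stopped at $T_d$. It stays above level $-r$ with probability $r/(r+d)\ge r/5$. Given this, it has the law of $R[T_r,T_{r+d}]$.

Under the conditional law, $\eta$ satisfies (\ref{gc}) at level $d$ with probability at least $p_0$, by the Markov property at $T_{d-1}$. It fails to be tame with probability at most $p_0/4$. By (\ref{first}) and (\ref{green}), the mean of $J(\omega,\eta)$ is at most $V_r(\omega)\le C_0D$, so $J(\omega,\eta)>4C_0D/p_0$ with probability at most $p_0/4$.

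Consequently, with probability at least $cr$, the path $\eta$ is tame, $\omega\oplus\eta\in\mathcal E$, and $(wF)(\omega\oplus\eta)\ge c\,(wF)(\omega)$. Write $r_x=r(X[0,T_x])$. By (\ref{BB}), the left side in the lemma is at most
\[
C\,\B_{x'}\Big[wF\,1_{\mathcal E}\int_S\frac{1_{\{r_x\ge1/(2A)\}}}{r_x}\,dx\Big],\qquad S=\{x\in[x'-4,x'-2]:X[T_x,T_{x'}]\mbox{ is tame}\}.
\]

2) Tameness passes to sub-paths, so $S$ is an interval. Let $x_0$ be its left endpoint. Suppose $x\in S$ and $\rho=2^{-l}<x-x_0$, with $l\ge0$. Only the tame part of the path after $T_{x-\rho}$ contributes to $V_\rho(X[0,T_x])$. So (\ref{V}), with $D$ in place of $A$, gives $r_x\ge\rho$. It follows that $\{x\in S:r_x=2^{-l}\}$ has length at most $2^{1-l}$ for every $l\ge0$. The inner integral is therefore at most $2(1+\log_2(2A))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kesten}]
Since $0<h_t\le Z_t=e^{o(t)}$, Laplace transforms in (\ref{ren}) give $\int e^{-\varepsilon v}\mu(dv)\le1$ for all $\varepsilon>0$. Thus $\mu(\mathbb R_+)\le1$. By (\ref{sumu}), it remains to prove that $\sum u_n=\infty$.

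Apply Lemma \ref{ext} with $F(\omega)=1_{\{r(\check\omega)\ge1/(2A)\}}$, integrate over $x'\ge5$, and reverse the bridges. If $F'$ is the indicator that the time spent below level $2$ is at most $D$, we get
\[
\int_3^\infty\B_x[w;\ A\mbox{-regular}]\,dx\le C\log A\int_5^\infty\B_x[wF';\ r\ge1/(2A)]\,dx .
\]
Apply the lemma again, with $F'$ and $x'=n+\frac12$, and sum over even $n\ge6$. The right side is at most
\[
C(\log A)^2\sum_n\B_{n+1/2}[wF';\ \mathcal E].
\]
Now remove the part of the bridge before $T_{1/2}$, using (\ref{BB}), (\ref{mult}) and (\ref{base}). What remains is a Brownian path stopped at $T_n$, with $b\ge e^{-c_1D}$. At level $n$ it has $\tau\in\T$ and $a(\omega^-)\ge e^{-c_1D}$, so $q_n\ge c$ by Lemma \ref{gate}. The $n$-th term is thus at most $Cu_n$. With Lemma \ref{hw},
\[
\tfrac12\log K-C\le C(\log\log K)^2\sum_nu_n .
\]
As $\varepsilon\to0$ we have $K\to\infty$, and so $\sum u_n=\infty$.
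\end{proof}

\section{Penalization and the measure $\W$}\label{sp}

\subsection{Construction of $\W$}

Choose blocks $(\omega_j,\tau_j)_{j\ge1}$ according to $\Lambda_0\otimes\Lambda\otimes\Lambda\otimes\cdots$, which makes sense by Theorem \ref{kesten}. Given the blocks, choose independent gates $\eta_j$ with laws proportional to
\[
w(\eta)\,e^{-\beta J(\omega_j,\eta)-\beta J(\eta,\omega_{j+1})}\,\nu(d\eta\mid\zeta=\tau_j).
\]
\emph{We define $\W$ as the distribution of $\omega_1\oplus\eta_1\oplus\omega_2\oplus\eta_2\oplus\cdots$}, and $\sigma_j$ as the time at which $\eta_j$ ends. Then $\sigma_j\ge j$, and $Y>2j-\frac12$ after $\sigma_j$. In particular $Y_t\to\infty$. A gate can only meet the two adjacent blocks. So iteration of (\ref{split}) gives, for every non-negative function $F$ of $(X[0,\sigma_j],\sigma_{j+1})$,
\begin{equation}\label{iter}
E[w_tF;\ \sigma_{j+1}\le t]=\W[F\,h_{t-\sigma_{j+1}};\ \sigma_{j+1}\le t].
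\end{equation}

\subsection{Convergence}

\begin{lemma}\label{ratio}
We have $h_t=e^{o(t)}$, and $h_{t-v}/h_t\to1$ locally uniformly in $v$. Consequently $H_t(\sigma_j>L)/h_t\to\mu^{*j}((L,\infty))$.
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, choose $L$ with $\int_{[1,L]}e^{\varepsilon v}\mu(dv)\ge1$. By (\ref{ren}) and induction, $e^{\varepsilon t}h_t\ge\inf_{[0,L]}h>0$ for all $t$. So $h_t=e^{o(t)}$.

Contracting a path increases $b$. Lemma \ref{dil} with $F=b$ therefore gives
\begin{equation}\label{mono}
h_{t+v}\le(1+o(1))\,h_t\quad\mbox{uniformly for bounded }v\ge0 .
\end{equation}
On the other hand, $\int_{[0,t]}(h_{t-v}/h_t)\,\mu(dv)\le1=\mu(\mathbb R_+)$. Hence $h_{t-v}/h_t\to1$ in $\mu$-measure. In particular there are bounded $v_t\ge1$ with $h_{t-v_t}/h_t\to1$. By (\ref{mono}), the convergence is uniform for $v\in[0,1]$, and so on compact sets. The last assertion follows from (\ref{ren}).
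\end{proof}

\begin{lemma}\label{tight}
Let $s>0$ and $e_t=\int_t^{t+1}E[w_u;G_u\le s]\,du$. Then $e_t/h_t$ is bounded, and for every $j$
\[
\lim_{L\to\infty}\limsup_{t\to\infty}\frac1{h_t}\int_t^{t+1}E[w_u;\ G_u\le s,\ \sigma_j>L]\,du=0 .
\]
\end{lemma}

\begin{proof}
Fix an even integer $\ell\ge2$, and let $\eta$ be a Brownian path stopped at $T_\ell$. For large $D_\ell$, the event $\mathcal A=\{I(\eta)<\frac12,\ \zeta(\eta)\le D_\ell,\ w(\eta)\ge1/D_\ell\}$ has positive probability.

Let $\omega$ satisfy $G\le s$ and $I<\ell$. It spends time at most $s$ at or below level $0$. Since $\check\eta$ is an initial part of $R$, (c) gives $E[J(\eta,\omega)]\le2s/\pi$. Also $b(\eta\oplus\omega)=b(\eta)$. By Jensen's inequality,
\begin{equation}\label{prefix}
E[(wb)(\eta\oplus\omega);\mathcal A]\ge c\,w(\omega),\qquad c=c(s,\ell).
\end{equation}
By (ii), the marks of $\eta\oplus\omega$ above level $\ell$ are those of $\omega$, and there are at most $\ell/2$ others. The Markov property at $T_\ell$ yields
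\begin{equation}\label{cmp}
\int_t^{t+1}E[w_u;\ G_u\le s,\ I_u<\ell,\ \sigma_j>L]\,du\le C\int_t^{t+1+D_\ell}H_u(\sigma_{j+\ell/2}>L)\,du .
\end{equation}

If $G_u\le s$ and $I_u\ge\ell$, then $T_{-\ell}\le s$, and $X[T_{-\ell},u]$ also has $G\le s$. For $t\ge s$, such paths contribute to $e_t$ at most
\[
\varepsilon_\ell\sup_{0\le v\le s}e_{t-v},\qquad\mbox{where }\ \varepsilon_\ell=E[w_s^*;T_{-\ell}\le s]\to0\ \mbox{ as }\ell\to\infty .
\]
Take $\varepsilon_\ell\le1/4$ and $L=0$. Lemma \ref{ratio} gives $e_t/h_t\le C+\frac12\sup_{[t-s,t]}(e/h)$ for large $t$. As $e/h$ is locally bounded, it is bounded. For the second assertion, let $t$, then $L$, then $\ell$ tend to infinity in (\ref{cmp}) and the last display.
\end{proof}

Write $m_t[F]=E[w_tF(X[0,t])]/h_t$. Consider the measure $dv\,m_{t+v}$, $v\in[0,1]$, restricted to $\{G\le s\}$. By (\ref{iter}) and the last two lemmas, the mass of $\{\sigma_{j+1}=\infty\}$ tends to $0$, and
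\begin{equation}\label{avg}
\mbox{the law of }(v,X[0,\sigma_j])\mbox{ converges in total variation to its law under }dv\,\W(\cdot\,;G\le s).
\end{equation}
Hence $\W(G\le s)<\infty$, and $\W$ is absolutely continuous with respect to $P$ on every $\F_L$. The next lemma removes the average over $v$.

\begin{lemma}\label{fixed}
Fix $s,x>0$. Uniformly over the functionals $0\le F\le1$ which vanish when $G>s$ and depend only on the path up to time $x\vee G^x$,
\[
m_t[F]-\int_0^1\W[F(X^{1+v/t})]\,dv\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
For $\theta\in[1,2]$, $F(X^\theta)$ vanishes when $G>2s$. It depends only on $X[0,\sigma_j]$ if $j\ge2x+1$. By Lemmas \ref{dil}, \ref{ratio} and \ref{tight},
\[
m_t[F]=\int_0^1m_{t+v}[F(X^{1+v/t})]\,dv+o(1)
\]
uniformly in $F$. Now apply (\ref{avg}) with $2s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
1) We check continuity as $\theta\downarrow1$ of the functionals that we need. By absolute continuity and $Y_t\to\infty$, for fixed $L>0$ and $x\ge0$ we have $\inf_{u\ge L}Y_u\ne x$, $\W$-a.e. So the indicator of $\{G^x\le L\}$ at $X^\theta$ converges a.e.\ to its value at $X$. The same holds for $\{I<y\}$ and $\{\sup_{[0,s]}|Y|<y\}$.

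Let $\omega$ be an independent Brownian path of duration $s$. For fixed $L$, (\ref{JJ}) and the continuity of $J^\delta$ show that $J(\omega,X^\theta[0,L])\to J(\omega,X[0,L])$ in $P\otimes P$-probability. By absolute continuity and $Y_t\to\infty$, it follows that $J(\omega,X^\theta)\to J(\omega,X)$ in $P\otimes\W$-measure on each set $\{G\le L\}$.

2) Put $F_\omega=e^{-\beta J(\omega,X)}1_{\{I<Y_s(\omega)\}}$. By (\ref{mult}), the density of $m_t(\cdot\,;G\le s)$ with respect to $P$ on $\F_s$ is
\begin{equation}\label{dens}
w(\omega)\,\frac{h_{t-s}}{h_t}\,m_{t-s}[F_\omega].
\end{equation}
Truncate $F_\omega$ by setting it to $0$ unless $G(X)\le L$ and $\sup|Y(\omega)|<x/2$. Lemma \ref{fixed} applies to the truncated functional $F_\omega^{x,L}$. By step 1 and $w_s\in L^1$, the truncated density converges in $L^1(P)$ to $w(\omega)\W[F_\omega^{x,L}]$.

The mass removed by the truncation is at most the $m_t$-measure of
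\[
\{G\le s\}\cap\Big(\{\sup_{[0,s]}|Y|\ge x/2\}\cup\{G^x>L\}\Big).
\]
By Lemma \ref{fixed} and step 1, this converges to the $\W$-measure of the same event, which tends to $0$ as $L\to\infty$ and then $x\to\infty$. So (\ref{dens}) converges in $L^1(P)$ to $w(\omega)\Psi(\omega)$. By (\ref{avg}), the limit is the density of $\W(\cdot\,;G\le s)$. This proves points 2 and 3.

3) Since $\Lambda_0\ge\Lambda$, $\W$ is not zero. Since $I$ and $J(\omega,X)$ are a.e.\ finite, $\Psi(\omega)>0$ for a.e.\ $\omega$ ending at a sufficiently high level. Thus $\W(G\le s)>0$, which completes point 1.
\end{proof}

\section{Study of the $Q$-process with drift}\label{sq}

In this section $\lambda>0$. A superscript $(0)$ refers to the parameters $(\beta,0)$.

\begin{lemma}\label{tail}
We have $m_t(G\ge j)\le Ce^{-cj}$ for all $t$ and $j\ge0$.
\end{lemma}

\begin{proof}
1) We first show that $\delta:=\kappa(\beta,\lambda)-\kappa(\beta,0)$ is positive. On gates of duration in $[1,2]$, the ratio $w/w^{(0)}$ is bounded above and below. So the same $\T$ and $c_1$ serve for both weights. If $\delta\le0$, then (\ref{un}) gives $u_n\ge ce^{\lambda n}u_n^{(0)}$. But $u_n\le1$, since by Theorem \ref{kesten} it is the probability that a renewal process visits $n$. Hence $\sum u_n^{(0)}<\infty$, contradicting Theorem \ref{kesten} for $\lambda=0$.

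2) Let $d_j=\inf\{u\ge j:Y_u\le0\}$. If $G_t\in[j,j+1)$, then $d_j\le t\wedge(j+1)$ and $X[d_j,t]$ has $G\le1$. As $Y_{d_j}\le0$,
\[
E[w_{d_j};\,d_j\le j+1]\le Ce^{-\delta j}Z_j^{(0)}\le Ce^{-\delta j/2}.
\]
By Theorem \ref{main} and Lemma \ref{ratio}, for $u\le t$,
\[
E[w_u;G_u\le1]\le Ch_u\le Ce^{\delta(t-u)/4}h_t .
\]
The Markov property at $d_j$ gives $m_t(j\le G<j+1)\le Ce^{-\delta j/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{drift}]
1) By Lemma \ref{tail} and Theorem \ref{main}, $\W$ is finite, $Z_t/h_t$ tends to its total mass, and $Q_t\to Q$ in total variation on $\F_s$. The density of $Q_t$ on $\F_s$ is
\[
w(\omega)\,\frac{h_{t-s}}{Z_t}\,m_{t-s}[e^{-\beta J(\omega,X)}].
\]
It converges in probability to $M_s$, by Lemmas \ref{fixed} and \ref{tail} and step 1 of the preceding proof. This gives point 1.

2) We show that $\mu$ has finite mean. The measure $Q_u$ is invariant under reversal of $X[0,u]$. By step 1, there are $s$ and an even $\ell$ such that, for large $u$, with $Q_u$-probability at least $1/2$ both the path and its reversal have $G\le s$ and $I<\ell$.

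Let $\omega$ be such a path, with $u>s$. Put a path $\eta$ before it as in (\ref{prefix}). Put a copy $\eta'$ of $R[0,T_d]$ after it, where $d\in[\ell+2,\ell+4)$ is chosen to make the final level $n$ an even integer. The pieces $\eta$ and $\eta'$ are disjoint, and $E[J(\omega,\eta')]\le2s/\pi$ by (c). With probability at least $p_0/2$, the path $\eta'$ satisfies (\ref{gc}) at level $d$, and its duration, $1/w(\eta')$ and $J(\omega,\eta')$ are bounded by a constant. In that case the whole path has $q_n\ge c$.

The last-exit decomposition of $X[0,T_n]$ at level $z$, integrated over $z$ in an interval $\Delta\subset(0,n)$, reads
\[
|\Delta|\,P(X[0,T_n]\in\cdot)=\mathbf P(\cdot\,;\ Y_\zeta\in\Delta,\ \sup Y<n)\oplus\tfrac12\B_{n-Y_\zeta}.
\]
Use it with $\Delta=(n-\ell-4,n-\ell-2]\cap(0,n)$ and sum over even $n$. By the remark following (\ref{un}), the renewal measure $U=\sum_{j\ge1}\mu^{*j}$ satisfies
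\[
U([t,t+C])\ge c\int_t^{t+1}Z_u\,du\ge c
\]
for large $t$. By the elementary renewal theorem, $\mu$ has a finite mean $\bar\mu$.

3) Since $U([t,t+C])$ is bounded, the same inequality and Lemma \ref{ratio} show that $h$ is bounded. By (\ref{ren}),
\[
\int_0^\infty e^{-\varepsilon t}h_t^0\,dt=\int(1-e^{-\varepsilon v})\,\mu(dv)\int_0^\infty e^{-\varepsilon t}h_t\,dt\le\bar\mu\,\sup h .
\]
So $h^0$ is integrable, and $t\mapsto\int_t^{t+1}h^0_u\,du$ is directly Riemann integrable. The law $\mu$ has a density, because $\tau$ has one. By the key renewal theorem, $\int_t^{t+1}h_u\,du\to\bar\mu^{-1}\int_0^\infty h^0_u\,du>0$. By Lemma \ref{ratio}, $h_t$ has the same limit. Hence $Z_t$ has a finite positive limit, which is point 2.

4) Under $Q$, the paths $X[\sigma_j,\sigma_{j+1}]$, $j\ge1$, form a stationary $1$-dependent sequence, and $\sigma_j/j\to\bar\mu$. Since $M_n\le w_n$ and $E[w_n^2]\le E[w_1^2]^n$, we have $Q(\sup_{u\le n}|X_u|>Cn)\le e^{-n}$ for large $C$. So the diameter of the $j$-th path is a.s.\ $O(j)$. The Borel--Cantelli lemma along even $j$ shows that this diameter is integrable.

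By the law of large numbers, $X_t/t$ converges a.s.\ to $Q[X_{\sigma_2}-X_{\sigma_1}]/\bar\mu$. The first coordinate of this limit is at least $2/\bar\mu$, and the second is $0$ by symmetry.
\end{proof}

\section{Further developments}\label{sf}

\begin{enumerate}
\item We have not proved convergence of the planar Edwards measure with neither drift nor constraint. Our renewals occur on parallel lines, and the unconstrained path is not expected to have any. For $\lambda=0$ we also do not know whether $1_{\{G_t\le s\}}$ can be replaced by a function of $I_t$ alone.
\item By analogy with the conjectures of \cite{LSW}, the polymer of Theorem \ref{half} should have $\mathrm{SLE}_{8/3}$ as its large-scale limit. The measure $\W$ allows this to be stated without a lattice.
\item The three-dimensional Edwards measure is singular with respect to Wiener measure (see \cite{Na} for references). Our proof, which uses the density $w$ throughout, does not cover it.
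\end{enumerate}

\end{document}
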